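\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathscr L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Err}{Err}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
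\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Localization at all energies for the continuous\\ Anderson hamiltonian in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the renormalized operator $\HH=-\Delta+\xi$ on $\R^2$, where $\xi$ is a Gaussian white noise. We prove that its spectrum is almost surely pure point on the whole real line, that it has an orthonormal basis of exponentially decaying eigenfunctions, and that exponential dynamical localization holds on every bounded interval of energies. The estimates are uniform on large tori. No assumption is made on the energy or on the strength of the noise.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper determines the spectral type of the Anderson hamiltonian
\[
\HH=-\Delta+\xi
\]
on the plane, where $\xi$ is a real Gaussian white noise. The operator is the limit of $-\Delta+\xi_\eps+c_\eps$, where $\xi_\eps$ is a mollification of $\xi$ and $c_\eps=\frac1{2\pi}\log\frac1\eps+O(1)$. Allez and Chouk \cite{AC} constructed it on the tori $\T_n=\R^2/n\Z^2$. Ueki \cite{Ue1} and Hsu and Labb\'e \cite{HsL} proved that on $\R^2$ the limit exists in the strong resolvent sense, is self-adjoint, and almost surely has spectrum $\R$.

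The main question raised in \cite{AC} concerns the limit of large volume. Its authors expected the lowest eigenfunctions to localize, but conjectured that the spectrum would become continuous, in contrast with the lattice model. The lowest eigenvalues \cite{CvZ} and the integrated density of states \cite{Ma} have been studied since then, and in dimension one Dumaz and Labb\'e \cite{DL} proved localization at all energies. In higher dimension the usual methods need the spectrum to be sparse, which confines them to very negative energies; see \cite{FLM} for regular Gaussian potentials and \cite{Ue2} for the planar white noise.

The scaling theory of \cite{AALR} predicts that in dimension two all states are localized. For the Anderson model on $\Z^2$ with uniformly distributed potentials, a recent preprint of OpenAI \cite{OAI} obtains pure point spectrum at every disorder. It does not assert exponential decay of the eigenfunctions or dynamical localization. We know of no earlier result at all energies for a continuum Schr\"odinger operator with a stationary, short range random potential on the plane.

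For $x\in\Z^2$, let $\one_x$ be the indicator of the \emph{cell} $Q_x=x+[-\frac12,\frac12)^2$. Let $P_\lambda$ be the orthogonal projection on $\ker(\HH-\lambda)$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

\begin{theorem}\label{main}
Almost surely, the operator $\HH$ on $L^2(\R^2)$ has pure point spectrum. For every bounded interval $I$ there exist $C,c>0$ such that, for all $x,y\in\Z^2$,
\begin{equation}\label{corr}
\E\Big[\sum_{\lambda\in I}\|\one_xP_\lambda\one_y\|_1\Big]\le Ce^{-c|x-y|}.
\end{equation}
The bound \eqref{corr} also holds on $\T_n$, uniformly in the integer $n\ge10$.
\end{theorem}

\begin{corollary}\label{cor}
Almost surely, $L^2(\R^2)$ has an orthonormal basis of exponentially decaying eigenfunctions of $\HH$. For every bounded interval $I$,
\[
\E\Big[\sup_{t\in\R}\|\one_xe^{-it\HH}\one_I(\HH)\one_y\|_1\Big]\le Ce^{-c|x-y|}.
\]
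\end{corollary}

\begin{remark}
After a dilation, $-\Delta+g\xi$ has the law of $g^2\HH$ plus a constant, so these results hold for every coupling $g\neq0$. The spectrum fills the real line but has no continuous part. Read as a statement on the spectral type, the conjecture of \cite{AC} is therefore false. Our proof is not quantitative and gives no bound on the localization length as the energy grows.
\end{remark}

We follow the strategy of \cite{OAI}. One attaches absorbing channels to the system and measures transport by a Dirichlet energy built from the scattering matrix. Replacing a rank one channel by a real Cauchy variable lowers this energy on average. This is related to the equivalence between B\"uttiker's voltage probes and phase averaging \cite{FSPB}. From \cite{OAI} we take this energy, the truncated Cauchy laws, and the idea of hiding ever rarer resonant cells in the true disorder. Section \ref{sec:vanish} works out the plan described in the introduction of that paper: a first variation, a logarithmic capacity and an analytic test. The use of weak absorption and resampling in the last step is also indicated there. No result of \cite{OAI} is used.

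The continuum brings a new obstruction. A local change of the potential has infinite rank, and for channels of higher rank the energy need not decrease. The increase comes from pairs of nearly degenerate resonances. These can be arbitrarily narrow, and they can be concentrated at the edge of the region over which one averages. Four ingredients deal with this:
\begin{itemize}
\item a closing estimate in arbitrary rank when there is at most one resonance (Lemma \ref{onepole});
\item a level repulsion estimate for an arbitrary dissipative exterior (Proposition \ref{weak});
\item a barrier and a well which create one narrow resonance coupled to a given wave (Proposition \ref{trap});
\item an observability estimate which bounds all errors by a small fraction of the energy (Lemma \ref{observe}).
\end{itemize}
Section \ref{sec:local} collects the tools, and Section \ref{sec:scatt} treats the closing of one channel in a fixed potential. The white noise is decomposed in Section \ref{sec:ports}, and the energies are compared in Section \ref{sec:comp}. Section \ref{sec:vanish} proves that large annuli are insulating, and Section \ref{sec:loc} deduces the main results. Propositions \ref{weak} and \ref{trap} are proved in the appendix.

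\section{Local estimates and spectral averaging}\label{sec:local}

We fix $E\in\R$ and set $\LL=\HH-E$. The constants $C,c$, and those implicit in $\lesssim$, may depend on $E$. Distances between cells are taken in the maximum norm. We write $A^+$ for the $1$-neighbourhood of a set $A$, and $\|u\|_A$ for the norm in $L^2(A)$. If $\Psi$ is an operator with values in $L^2$, then $\|\Psi\|_A=\|\one_A\Psi\|_2$. We use freely the estimates of Caccioppoli, De Giorgi and Harnack for equations in divergence form \cite[Chapter 8]{GT}.

\subsection{Tame discs}

We use the change of unknown of \cite{HaL}. Let $X$ be the convolution of $\xi$ with a smoothly truncated Green function of $-\Delta$, and let $Z=\lim_\eps(|\nabla X_\eps|^2-c_\eps-\Delta X_\eps-\xi_\eps)$. For $\kappa>0$, the local norm of $X$ in $\mathscr C^{1-\kappa}$ has Gaussian tails, and that of $Z$ in $\mathscr C^{-\kappa}$ has exponential tails. In an open set $O$, the equation $\HH u=f$ means that $v=e^Xu\in H^1_{\rm loc}(O)$ and
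\begin{equation}\label{weakeq}
-\dv(e^{-2X}\nabla v)-Ze^{-2X}v=e^{-X}f .
\end{equation}
This notion depends only on the noise in $O$, since changing $\xi$ elsewhere changes $X$ by a function which is smooth in $O$. Adding a bounded function $V$ to $\xi$ replaces $\HH$ by $\HH+V$.

\begin{definition}
Fix $\alpha\in(0,\frac12)$ below the De Giorgi exponents of the equations that follow. A disc of centre $y$ and radius $r$ is \emph{tame} if it carries a real solution of $\LL\psi=0$ with $\psi(y)=1$ and $|\psi(y')-\psi(y'')|\le\frac12(|y'-y''|/r)^\alpha$. For $N\ge1$, a set is \emph{$N$-tame} if all discs of radius $1/N$ centred in it are tame.
\end{definition}

In a tame disc, $\LL u=f$ is equivalent to the uniformly elliptic equation
\begin{equation}\label{doob}
-\dv\big(\psi^2\nabla(u/\psi)\big)=\psi f .
\end{equation}

\begin{lemma}\label{tame}
A cell fails to be $N$-tame with probability at most $Ce^{-cN^{3/2}}$. If $A$ is $N$-tame for $\LL$ and $V$ is real with $|V|\le N^2$, then $A$ is $CN$-tame for $\LL+V$.
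\end{lemma}

\begin{proof}
Let $r=1/N$ and $\kappa=1/4$. Outside an event of the stated probability, $r^{1-\kappa}\|X\|_{\mathscr C^{1-\kappa}}$ and $r^{2-\kappa}\|Z+E\|_{\mathscr C^{-\kappa}}$ are small near the cell. On a disc of radius $2r$, after rescaling, the equation for $v$ reads $-\dv(a\nabla v+bv)+b\cdot\nabla v=0$, with $a-1$ and $b$ small in $L^\infty$. Its solution with boundary value $1$ is close to $1$ in $\mathscr C^\alpha$ on the disc of radius $r$. A multiple of $e^{-X}v$ is the required function. For the second claim, argue in the same way from \eqref{doob} on a smaller disc.
\end{proof}

\begin{lemma}\label{elliptic}
Let $A$ be $N$-tame, let $A'$ be its $1/N$-neighbourhood, and set $\nn u=\|u\|_{A'}+\|\LL u\|_{A'}$.
\begin{enumerate}
\item[(i)] $\sup_A|u|\lesssim N\nn u$.
\item[(ii)] Let $\theta$ be Lipschitz and compactly supported, with $\nabla\theta=0$ outside $A$. There are linear maps $\Xi_1,\Xi_2$ into $L^2(A')$, depending only on $\theta$ and on the operator in $A'$, such that
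\[
\int\theta\,(u\LL v-v\LL u)=\int v\,\Xi_1u+\int\LL v\;\Xi_2u,\qquad \|\Xi_iu\|\lesssim N\|\nabla\theta\|_\infty\nn u .
\]
\item[(iii)] If $A=Q$ is a cell and $B\subset Q$ is a disc of radius $1/(100N)$, then
\[
\|u\|_Q^2\le10^{-6}\|u\|_{Q^+}^2+\exp(C^N)\big(\|u\|_B^2+\|\LL u\|^2_{Q^+}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) is the local bound for \eqref{doob}. The left side in (ii) equals $\int\nabla\theta\cdot j$, where $j=\psi^2(a\nabla b-b\nabla a)$ on each tame disc, with $a=u/\psi$ and $b=v/\psi$. Caccioppoli's inequality bounds it by $CN\|\nabla\theta\|_\infty\nn u\,\nn v$. The Riesz representation on the space of pairs $(v,\LL v)$ gives $\Xi_1,\Xi_2$.

For (iii) we use the three spheres inequality \cite[Theorem 1.10]{ARRV}. If $\dv(a\nabla v)=0$ in the plane, with $a$ real, measurable and uniformly elliptic, and $B'\subset B''\subset B'''$ are concentric discs, then $\|v\|_{B''}\le C\|v\|_{B'}^\beta\|v\|_{B'''}^{1-\beta}$. Here $C$ and $\beta>0$ depend only on the ellipticity and on the ratios of the radii. A right-hand side is removed by solving a Dirichlet problem. We iterate along chains of $O(N)$ discs and conclude by Young's inequality.
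\end{proof}

The three spheres inequality also gives unique continuation. Hence $\LL-i\Gamma$ is invertible on a torus as soon as the bounded function $\Gamma\ge0$ is positive on an open set. Its inverse $G$ is symmetric, $G^\top=G$, and
\[
\im G=G^*\Gamma G=G\Gamma G^*.
\]
On $\R^2$, the disc of radius $R$ is almost surely $O(\log R)$-tame. So (ii) extends to functions $\theta$ which are constant near infinity, provided $u,v,\LL u,\LL v\in L^2$. In particular, $\HH$ is symmetric on $\{u\in L^2:\HH u\in L^2\}$. This operator extends the self-adjoint operator of \cite[Theorem 1]{HsL}, because Caccioppoli's inequality allows one to pass to the limit in \eqref{weakeq}. The two operators therefore coincide.

\subsection{Averaging over one coordinate of the noise}

Let $0\le\Gamma\le2$ be positive on an open set, with $\inf\Gamma>0$ in the case of $\R^2$. Let $0\le\chi\le1$ have bounded support, with $\{\chi>0\}$ open up to a null set. For $\im z\ge0$, set
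\[
G_z=(\LL-i\Gamma-z\chi)^{-1},\qquad K(z)=\chi^{1/2}G_z\chi^{1/2}.
\]
On $L^2(\{\chi>0\})$, the operators $K(z)$ are injective and satisfy the resolvent identity, $\im K(z)\ge0$ and $\|K(z)\|\le1/\im z$. Thus $K(z)=(\mathcal A-z)^{-1}$, with $-\mathcal A$ maximally dissipative.

\begin{lemma}\label{avg}
Let $v$ be a real random variable with density at most $P(1+v^2)^{-2}$.
\begin{enumerate}
\item[(i)] $\E\big[(1+v^2)\|\Gamma^{1/2}G_v\chi^{1/2}M\|_2^2\big]\lesssim P\|M\|_2^2$.
\item[(ii)] $\PP(\|M_1K(v)M_2\|_2>\lambda)\lesssim P\|M_1\|_2\|M_2\|_2/\lambda$.
\item[(iii)] If $A$ is $N$-tame and $\chi\ge\chi_0$ on its $1/N$-neighbourhood, then
\[
\chi_0\,\E\tr(\one_A\im G_v)\lesssim PN^2|A|,\qquad
\PP(\chi_0\|\one_AG_v\one_A\|>\lambda)\lesssim PN^2(1+|A|)\lambda^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) follows from the Herglotz bound $\int\im\langle a,K(v)a\rangle\,dv\le\pi\|a\|^2$. By \cite[Lemma 3.1]{AENSS}, the set of $v$ in (ii) has Lebesgue measure at most $C\|M_1\|_2\|M_2\|_2/\lambda$, with a universal $C$, for the resolvent of any maximally dissipative operator.

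By Lemma \ref{elliptic}(i), $G_i(\Gamma+\chi)^{1/2}$ maps $L^2$ to $L^\infty(A)$ with norm $\lesssim N\chi_0^{-1/2}$. Hence
\begin{equation}\label{HS}
\chi_0\tr(\one_A\im G_i)=\chi_0\|\one_AG_i(\Gamma+\chi)^{1/2}\|_2^2\lesssim N^2|A|.
\end{equation}
Point (iii) follows from (i) and (ii), on using $G_v=G_i+(v-i)G_v\chi G_i$ once or twice.
\end{proof}

We usually take for $v$ the \emph{coordinate of $\xi$ along $\chi$}, that is $\int\xi\chi/\int\chi^2$. It is Gaussian with variance $1/\int\chi^2$, and independent of $\xi-v\chi$.

\subsection{Cut-off functions and screening}

Fix a large $N_0$. Declare some points $x\in\Z^2$ \emph{good}, in such a way that $Q_x^+$ is $N_0$-tame for good $x$. Given a set of cells $A$, let $d(x)$ be the least number of good points outside $A$ on a path from $A$ to $x$ with steps of length one. The bilinear interpolation $\theta_{k,l}$ of $\min(1,(d-k)_+/l)$ has gradient at most $2/l$, supported in an $N_0$-tame set.

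Suppose that goodness has a fixed range of dependence and probability close enough to one. Counting self-avoiding paths shows that, for each $x$,
\begin{equation}\label{peierls}
\PP(\text{some path from $x$ to distance $r$ has fewer than $cr$ good points})\le Ce^{-cr}.
\end{equation}

\begin{lemma}\label{screen}
On a torus, suppose that $0\le\Gamma\le2$ and that $\Gamma\ge\tau>0$ on $(Q_x^+)^+$ for each good $x$. If $(\LL-i\Gamma)u=0$ outside $A$, then
\[
\int_{\{d\ge k\}}\Gamma|u|^2\le Ce^{-c\tau k}\int_{A^c}\Gamma|u|^2,\qquad k\ge1 .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{elliptic}(ii) to $u$, $\bar u$ and $\theta_{k,l}$. For $k>5$, this bounds the integral over $\{d\ge k+l+5\}$ by $C/(l\tau)$ times the integral over $\{d\ge k-5\}$. Take $l=2C/\tau$ and iterate.
\end{proof}

\section{Schr\"odinger operator with absorbing channels}\label{sec:scatt}

\subsection{The scattering matrix and its energy}

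Until Section \ref{sec:loc} we work on $\T_n$. A \emph{channel} is a pair $(\chi,\eta)$, where the weight $0\le\chi\le1$ is supported in one cell and $\eta>0$ is its strength. A \emph{state} consists of a real potential, which defines $\LL$, and of finitely many channels with total absorption $\Gamma=\sum_c\eta_c\chi_c\le2$. Let $Y(a_c)_c=\sum_c(\eta_c\chi_c)^{1/2}a_c$, where $a_c\in L^2(\{\chi_c>0\})$, and
\[
G=(\LL-i\Gamma)^{-1},\qquad S=1+2iY^\top GY .
\]
Since $\im G=G^*YY^\top G$, the operator $S$ is unitary. It is symmetric, and $S-1$ is Hilbert--Schmidt. Let $S_{AB}$ be its block between the channels of two sets of cells, and let $T_{xy}=\|S_{xy}\|_2^2$ for $x\ne y$. Then
\begin{equation}\label{ward}
\sum_{y\neq x}T_{xy}\le4\tr(\one_x\Gamma\im G).
\end{equation}
A function $f$ on the cells acts on the channels by multiplication. We define
\[
e_x(f)=\sum_yT_{xy}|f_x-f_y|^2,\qquad \QQ(f)=\frac12\sum_xe_x(f)=\frac12\|[f,S]\|_2^2 .
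\]
Functions with values in $\R^k$ are treated componentwise, and $\QQ(f,g)$ is the associated bilinear form.

\subsection{Closing a channel}

Fix a channel $(\chi,\eta)$ and put $z_0=i\eta$. To \emph{close} it at $z\in\R$ is to replace the term $-z_0\chi$ of the operator by $-z\chi$. More generally, for $\im z\ge0$, let $S(z)$ be the block of the scattering matrix on the other channels. Let $U(z)$ be the block from our channel to the others, and let $U=U(z_0)$. The resolvent identity gives
\begin{equation}\label{close}
\Delta(z):=S(z)-S(z_0)=U\gamma(z)U^\top,\qquad \gamma(z)=\frac{z-z_0}{2i\eta}\big(1+(z-z_0)K(z)\big).
\end{equation}

Let $F$ be a real function which vanishes on the cell of the channel. Let $q(z)$ be the value of $\QQ(F)$ at the parameter $z$, and let
\[
e(z)=\|FU(z)\|_2^2=4\im z\,\|\chi^{1/2}G_zYF\|_2^2 .
\]
Write $\{A,B\}=\tr(FAFB^*)$. Expanding the commutators and using $S(z)S(z)^*+U(z)U(z)^*=1$, we find
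\begin{equation}\label{diff}
q(z)-q(z')=-2\re\{S(z)-S(z'),S(z')\}-\{S(z)-S(z'),S(z)-S(z')\}.
\end{equation}

We close channels at random values. For $\eta\ll1$, let $\nu_{\eta,1}$ be the following law. Multiply the Cauchy law of scale $\eta$ by a fixed smooth cut-off $\varphi$, equal to one near $0$ and supported in $[-\frac18,\frac18]$. Restore the missing mass, which is $O(\eta)$, by adding a multiple of $\varphi(z)\,dz$. For $\eta\ll\rho$, let $\nu_{\eta,\rho}$ be the image of $\nu_{\eta/\rho,1}$ under multiplication by $\rho$. The \emph{drift} of a closing is the quadratic form $\mathcal D(F)=\E q(z)-q(z_0)$.

\begin{lemma}\label{crude}
Suppose that $z$ has law $\nu_{\eta,\rho}$, or that $\eta=1$ and $z$ is a centred Gaussian of variance $\frac12$. Then $\|\E\gamma\|\le C$ and $|\mathcal D(F)|\le Ce(z_0)$. For every bounded operator $M$, we have $\E\|M\Delta\|_2^2\le C\|MU\|_2^2$.
\end{lemma}

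\begin{proof}
Let $\Phi$ be analytic in the upper half-plane and continuous up to $\R$, with $\|\Phi(z)\|\le1/\im z$. Taylor's formula from $x+i$ to $x$, followed by two integrations by parts, gives
\begin{equation}\label{hilbert}
\Big\|\int_\R\Phi\phi\Big\|\lesssim\|\phi\|_{W^{2,1}} .
\end{equation}
Scale so that $\rho=1$. The truncated Cauchy law contributes $\frac1{2\pi i}\int\varphi(z)\frac{1+(z-z_0)K(z)}{z-\bar z_0}\,dz$ to $\E\gamma$, and this is bounded by \eqref{hilbert}. So are the contributions of the restored mass and of the Gaussian law.

Let $B$ be the diagonal block of the channel. Unitarity gives $U^\top S(z_0)^*=-BU^*$, and then
\[
\Delta\Delta^*=U(1+\gamma B+B^*\gamma^*)U^*.
\]
This proves the last claim. Finally $|\{\E\Delta,S(z_0)\}|\le\|\E\gamma\|\,e(z_0)$ and $|\{\Delta,\Delta\}|\le\|F\Delta\|_2^2$, so \eqref{diff} bounds the drift.
\end{proof}

The drift has a much better upper bound when the channel sees at most one resonance. We write $s_2$ for the second singular value.

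\begin{lemma}\label{onepole}
There is a universal $s_*>0$ such that, if $z$ has law $\nu_{\eta,\rho}$ and $s_2(\rho K(i\rho))\le s_*$, then
\[
\mathcal D(F)\lesssim e(i\rho)\,\big(\eta\|K(i\eta)\|+\eta/\rho\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Scale so that $\rho=1$, and put $e=e(i)$. The operator $K(i)$ has rank one, up to an error of norm $s_*$. For $|z|\le3$, inverting $1-(z-i)K(i)$ thus amounts to dividing by a scalar analytic function $1-\lambda(z-i)+O(s_*)$, with $|\lambda|\le1$. This function is bounded away from zero on one of the circles $|z|=1$, $|z|=2$. By Rouch\'e's theorem it has at most one zero $z_1$ inside that circle. Use \eqref{close} with base point $i$, and Cauchy's formula. For $|z|\le\frac12$ we get
\[
S(z)=\frac{U(i)\Pi U(i)^\top}{z-z_1}+A(z),\qquad A(z)=S(i)+U(i)\gamma_r(z)U(i)^\top .
\]
Here $\gamma_r$ is analytic, $\|\Pi\|+\|\gamma_r\|\le C$, and $\Pi$ is symmetric of rank at most one. The residue is therefore of the form $uu^\top$, with $\|Fu\|^2\lesssim e$.

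Note that $\E|z-z_0|^{1/2}\lesssim\eta^{1/2}$. If $u=0$ or $|z_1|\ge\frac14$, then \eqref{diff} shows that $|\nabla q|\lesssim e$ for $|z|\le\frac18$, and we are done. Otherwise $y_1=-\im z_1$ is positive and $\|u\|^2\lesssim y_1$, because $\|S(z)\|\le1$ for $\im z\ge0$. By \eqref{diff},
\[
-q(z)=\frac{(u^*Fu)^2}{|z-z_1|^2}+2\re\frac{a(z)}{z-z_1}+b(z),\qquad a(z)=\{uu^\top,A(z)\},
\]
with $|a|+|\nabla a|+|\nabla b|\lesssim e$. The numerator of the first term is nonnegative and $O(y_1e)$.

We have $|z-z_1|^{-2}\le-y_1^{-1}\im(z-z_1)^{-1}$ in the upper half-plane, with equality on $\R$. Consequently
\[
-q(z)\le\re\frac{c_1}{z-z_1}+2\re m(z)+b(z),\qquad m(z)=\frac{a(z)-a(z_1)}{z-z_1},
\]
again with equality on $\R$, where $|c_1|\lesssim e$. The Cauchy average of $(z-z_1)^{-1}$ is its value at $z_0$. By \eqref{hilbert}, its average under $\nu_{\eta,1}$ differs from this by $O(\eta)$. Moreover $|m(z)-m(z_0)|\lesssim e\min(1,|z-z_0|/|z_0-z_1|)$. Hence $\mathcal D(F)\lesssim e\,(\eta/|z_0-z_1|)^{1/2}$. It remains to note that $(z_1-z_0)^{-1}$ is an eigenvalue of $K(z_0)$.
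\end{proof}

Let $\Err$ be the right side of Lemma \ref{onepole} when its hypothesis holds, and $e(z_0)$ otherwise. In all cases $\mathcal D(F)\lesssim\Err$, and $\Err$ is linear and increasing in $F^2$.

\section{Absorbing channels hidden in the white noise}\label{sec:ports}

\subsection{Decomposition of the law of a cell}

Let $\mu$ be the law of the white noise on a cell. We write $\mu$ as a mixture of laws obtained by closing channels.

For a large integer $m$, put $r_m=(\log m)^{-0.95}$. We rescale the disc of radius $r_m$ at the centre of the cell to the unit disc $B_1$, and write $B_r$ for the concentric discs. A potential $V$ in these coordinates stands for $r_m^{-2}V(\cdot/r_m)$. Strengths are given in the original units. Changing units multiplies them by a power of $\log m$, which will never matter.

The noise is \emph{admissible} if $B_1$ is tame and $|\int_B\xi|\le\log m$ for all discs $B$ in the cell. This fails with a probability smaller than any power of $1/m$. Let
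\[
w(y)=\exp\Big(-\frac1{|y|-1/2}-\frac1{3/4-|y|}\Big)\one_{\{1/2<|y|<3/4\}} .
\]

\begin{definition}
A \emph{weak port} of generation $m$ is a white noise conditioned to be admissible, with one channel $(w,\eta)$. The strength $\eta$ is uniform among the powers of two in $[\exp(-m^5),\exp(-m^{0.001})]$. The closing law is $\nu_{\eta,\rho}$ with $\rho=\eta^{1/8}$.

A \emph{trap port} of generation $m$ starts from the same noise. Set $\delta=\exp(-m^{0.02})$, $r=m^{-0.04}$ and $h=m^{0.2}$. Take $u,u'$ uniform in $[0,1]$, $y$ uniform in $B_{1/8}$, and $\eta$ uniform among the powers of two in $[\exp(-m^{0.07}),\exp(-m^{0.05})]$, all independently. Let $D=B(y,h^{-1/2})$ and
\[
V=u\one_{B_{1/4}}+h\one_{B(y,r)}.
\]
Let $\lambda$ be the smallest number for which $\LL+V-\lambda\one_D$ has a Dirichlet zero mode in $B_{1/5}$. We add $V-\lambda\one_D$ to the noise, and also $\eta u'\one_D$ in the original units. There are two channels. The \emph{trap channel} $(\one_D,\eta)$ has closing law $\nu_{\eta,\delta}$. The \emph{companion} $(w,\delta)$ is closed as in a weak port.

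A \emph{black cell} has generation $0$. Its potential is a white noise in which the variance of the cell average has been halved. It has the channel $(\one_Q,1)$, closed at a Gaussian value of variance $\frac12$.
\end{definition}

By \eqref{doob} and the min-max principle, $h\le\lambda\le Ch$. Given the weights and strengths of its channels, the potential of a port has law at most $e^{m/2}\mu$, before and after each closing. Indeed, the coefficient of $\one_D$ has conditional density at most $1/\eta$ on a deterministic interval of length $m$. For a fixed added potential $V'$ and an admissible $\xi$, the Cameron--Martin density is $\exp(\int\xi V'+\frac12\int V'^2)\le\exp(m^{0.45})$. For a black cell, the law is at most $\sqrt2\mu$ before closing, and equal to $\mu$ afterwards.

Fix a small $\eps_0>0$, then a large $m_0$, and put $q_m=\exp(-m^{0.01})$. Independently, each cell is:
\begin{itemize}
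\item black, with probability $1-\eps_0$;
\item a trap port of generation $m\ge m_0$, with probability $e^{-m}$;
\item a weak port of generation $m\ge m_0$, with probability $e^{-m}q_m$.
\end{itemize}
Once closed, the ports account for a measure smaller than $\eps_0\mu$. In the remaining case the cell has no channel, and its potential is drawn from the normalized difference. Thus \emph{the potential is exactly a white noise once all channels are closed}.

The channel of a cell of generation $m$ is closed at rate $2$ from time $m$ on. In a trap port the trap channel is closed first, and then the companion, again at rate $2$. A cell is \emph{open} while it has one of these channels. The bounds on the densities give the following at time $t$.

\begin{lemma}\label{dom}
On the event that the cell is not open, the law of its potential lies between $(1-Ce^{-t/2})\mu$ and $\mu$. On the event that it is open, the joint law of its potential and its channels is at most $\mu\otimes\pi_t$, where $\pi_t$ is a measure of mass at most $Ce^{-t/2}$.
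\end{lemma}

A \emph{profile} $\mathbf t$ assigns a time $\mathbf t(x)$ to each cell. It defines a random state with independent cells. We may also add a deterministic \emph{mask} $\zeta$, which is a family of channels $(\one_x,\zeta_x)$, $0\le\zeta_x\le1$, that are never closed. Lemma \ref{dom} and Lemma \ref{avg}(iii) give
\begin{equation}\label{trace}
\E\tr(\one_x\im G)\le C,\qquad \E[\tr(\one_x\im G);\,x\text{ is open}]\le Ce^{-\mathbf t(x)/2}.
\end{equation}
These bounds also hold conditionally on the cells at distance more than two from $x$.

\subsection{Rough bounds on the range of the scattering matrix}

\begin{lemma}\label{tail}
The following bounds hold for every mask and all large $n$.
\begin{enumerate}
\item[(i)] For every $k$, $\ \E\sum_{|y-x|>r}T_{xy}\le e^{C_k(1+\max\mathbf t)}r^{-k}$.
\item[(ii)] Let $A,B$ be disjoint, and let $\mathbf t\le\mathbf t'$ agree outside $A\cup B$. From $\mathbf t$ to $\mathbf t'$, the quantity $\E\|S_{AB}\|_2^2$ grows at most by a factor $e^{C\max(\mathbf t'-\mathbf t)}$.
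\end{enumerate}
\end{lemma}

\begin{proof}
Run the times of the cells at speed at most one. Closing a channel $c$ increases $\|S_{AB}\|_2^2$ by at most $2\re\tr(S_{AB}^*\Delta_{AB})+\|\Delta_{AB}\|_2^2$. Let $S'$ be $S$ with the diagonal blocks of the channels removed, so that $\|S'\|\le2$. By Lemma \ref{crude}, the sum over $c$ of the rates times $\E\Delta$ is $S'MS'$, with $M$ block diagonal and bounded. The same lemma gives $\E\|\Delta_{AB}\|_2^2\lesssim\min(\|\one_AU_c\|_2^2,\|\one_BU_c\|_2^2)$.

Split the cells whose times are running into a set $A'$ disjoint from $B$ and a set $B'$ disjoint from $A$. The rate of increase of $\E\|S_{AB}\|_2^2$ is then at most
\[
C\,\E\big[\|S_{AB}\|_2^2+\|S_{A'B}\|_2^2+\|S_{AB'}\|_2^2\big].
\]
This proves (ii).

For (i), let $A^r$ be the $r$-neighbourhood of $A$. Let $\Theta_s(r)$ be the supremum of $\E\|S_{AB}\|_2^2/|A^r|$ over $\dist(A,B)\ge r$, for the profile $\min(\mathbf t,s)$. Taking $A'=A^{r/2}$ gives $\Theta_s(r)\le\Theta_0(r)+C\int_0^s\Theta_{s'}(r/2)\,ds'$. By \eqref{ward} and \eqref{trace}, $\Theta_s\le C$. At time $0$ most cells are black, so \eqref{peierls}, Lemma \ref{screen} and the conditional form of \eqref{trace} give $\Theta_0(r)\le Ce^{-cr}$. Gronwall's lemma applied to $\sup_rr^{k+2}\Theta_s(r)$ concludes.
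\end{proof}

\subsection{Two local estimates}

Let $t$ be large and $t/2\le m\le t+3$. Fix a cell $Q$, an arbitrary state outside $Q$, and a mask $\zeta\le e^{-\sqrt t}$. Let $F$ vanish near $Q$, with $|F|\le e^{2t^3}$. We call $\Psi=GYF$ the \emph{wave}, so that a channel $(\chi,\eta)$ of $Q$ has $e(i\eta)=4\eta\|\chi^{1/2}\Psi\|_2^2$. The next two propositions are proved in the appendix. Their constants do not depend on the exterior.

\begin{proposition}\label{weak}
Let $Q$ contain a weak port of generation $m$, or a trap port whose trap channel is closed. For the remaining channel $(w,\eta)$, given $\eta$,
\[
\E[\Err]\le t^C\big(\eta^{1/16}+e^{-\sqrt t}\big)\,\E\|w^{1/2}\Psi^\flat\|_2^2+e^{-t}.
\]
Here $\Psi^\flat$ is the wave when $Q$ has the channel $(w,1)$ and a random potential whose law does not depend on the exterior.
\end{proposition}

\begin{proposition}\label{trap}
Consider a trap port of generation $m$ in $Q$.
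\begin{enumerate}
\item[(i)] Its trap channel satisfies $\Err\le\delta^2\|w^{1/2}\Psi^b\|_2^2$. Here $\Psi^b$ is the wave when the trap channel and the multiples of $\one_D$ in the potential are removed.
\item[(ii)] Let $M=\exp(t^{0.002})$. Fix an admissible noise in $Q$, and suppose that $\|\one_QG\one_Q\|\le M$ before the port is inserted. Let $\psi=G\phi$, with $\phi=0$ on $Q$ and $\|\psi\|_Q\le M\|\psi\|_{B_{1/4}}$. If $\psi'$ is the solution with the same source after insertion, then
\[
\E\big[\eta\|\psi'\|_D^2\big]\ge M^{-C}\|\psi\|_Q^2 .
\]
\end{enumerate}
\end{proposition}

\section{Comparison of the energies}\label{sec:comp}

A profile is \emph{slow at level $t_0$} if it takes values in $[t_0,t_0^2]$ and has Lipschitz constant at most $t_0^{-20}$. Set
\[
\omega_x(f)=\sup_{y\ne x}\frac{|f_y-f_x|}{|y-x|^2},\qquad\Omega(f)=\sum_x\omega_x(f)^2 .
\]
If $f$ is $1$-Lipschitz then $\Omega(f)\le n^2$. If it is also supported in a square of side $R$, then $\Omega(f)\lesssim R^2$.

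\begin{proposition}\label{compare}
Let $t_0$ be large, $n\ge t_0^{20}$ and $\zeta\le e^{-t_0}$. Let $\mathbf t\le\mathbf t'$ be slow at level $t_0$. Let $f$ be deterministic, and let $\tilde f$ be a function of the state at $\mathbf t$ with $|\tilde f_x-\tilde f_y|\le|f_x-f_y|$ for all $x,y$. Then
\[
\E\QQ_{\mathbf t'}(\tilde f)\le\E\QQ_{\mathbf t}(\tilde f)+Ct_0^{-1}\big(\E\QQ_{\mathbf t}(f)+\Omega(f)\big).
\]
\end{proposition}

We interpolate with the slow profiles $\min(\mathbf t',\max(\mathbf t,t))$, for $t_0\le t\le t_0^2$. Fix $t$ and a cell $x$ whose time is running, hence equal to $t$. Put $J=t^8$. All times within distance $2J$ of $x$ lie in $[t-1,t+1]$. We shall prove that closings in $x$ increase $\E\QQ(\tilde f)$ at rate at most
\begin{equation}\label{rate}
Ct^{-20}\Big(\sum_{|y-x|\le J}\E e_y(f)+\omega_x(f)^2\Big).
\end{equation}
The sum of \eqref{rate} over $x$ is $\lesssim t^{-4}(\E\QQ(f)+\Omega(f))$. The proposition follows by Gronwall's lemma for $\tilde f=f$, and then by integration for general $\tilde f$.

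\subsection{Reduction to a local quantity}

Normalize $\omega_x(f)=1$. Split $\tilde f-\tilde f_x$ into its restriction $\tilde F$ to $\{y:2J\le|y-x|\le e^{t^3}\}$ and a remainder. By Lemma \ref{crude} and Cauchy--Schwarz, the drift is at most
\[
\mathcal D(\tilde F)+Ct^{-20}e_x(f)+Ct^{20}\sum_{|y-x|<2J\text{ or }|y-x|>e^{t^3}}T_{xy}|y-x|^4 .
\]
By \eqref{trace} and Lemma \ref{tail}(i), the last sum has expectation $\lesssim J^4e^{-t/2}+e^{Ct^2-t^3}$ on the event that $x$ is open. So only $\mathcal D(\tilde F)$ remains. It is bounded by $C\Err$, computed with the deterministic function $F$ obtained by restricting $|f-f_x|$ in the same way. From now on $\Psi=GYF$, so that
\begin{equation}\label{psi}
\Psi\Psi^*\le e^{4t^3}\im G .
\end{equation}

Let $U_j$ be the block of cells within distance $j$ of $x$. Let $\Psi^j$ be the wave when the content of $U_j$ is replaced by a white noise with absorption $\one_{U_j}$. The mask is always kept. Set
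\[
a_j=\E\|\Psi^j\|_{U_j}^2 .
\]
This number controls what can be absorbed in the block, whatever its content.

\begin{lemma}\label{collar}
Let $10\le j\le J$. Fix any content of $U_{j-6}$, with absorption $\Gamma_{\rm in}$ there, and average over the other cells. Then $\E\|\Gamma_{\rm in}^{1/2}\Psi\|_2^2\le t^C(a_j+1)$.
\end{lemma}

\begin{proof}
Let $R=U_j\setminus U_{j-6}$. By Lemma \ref{dom}, at the cost of a factor $2$, we may assume that $R$ carries a white noise and fixed channels. Let $v$ be the coordinate of this noise along $\one_R$. Define $\Psi^0$ like $\Psi^j$, with the noise $\xi-v$ on $R$ and an independent noise in $U_{j-6}$. The resolvent identity gives $\|\Psi^0\|_{U_j}\le(1+|v|)\|\Psi^j\|_{U_j}$. Since $\Psi^0$ is independent of $v$, we get $\E\|\Psi^0\|^2_{U_j}\lesssim a_j$.

Let $\theta$ be a cut-off equal to $0$ on $U_{j-4}$ and to $1$ outside $U_{j-3}$. On its support, the two operators differ by a term $(O(1)+v)\one_R$. Apply Lemma \ref{elliptic}(ii) to the columns of $\Psi^0$ and of $G\Gamma_{\rm in}^{1/2}$. This gives
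\[
\Gamma_{\rm in}^{1/2}\Psi=\Gamma_{\rm in}^{1/2}G\one_R(M_0+vM_1),\qquad\|M_0\|_2+\|M_1\|_2\lesssim\|\Psi^0\|_R+N\|\Psi^0\|_{R'} .
\]
Here $R'=U_{j-2}\setminus U_{j-5}$ is $N$-tame for $\xi-v$, and $M_0,M_1$ do not depend on $v$. We average over $v$ by Lemma \ref{avg}(i). The event $N\le t^3$ contributes at most $t^Ca_j$. By \eqref{HS} and \eqref{psi}, $\|\Psi^0\|^2_{R'}\le t^CN^2e^{4t^3}$. So the event $N>t^3$ contributes at most $1$, by Lemma \ref{tame}.
\end{proof}

Put $b=\lceil t^4\rceil$. Lemma \ref{avg}(iii) and \eqref{psi} give $a_j\lesssim j^2e^{4t^3}$. The sequence $a_{10},a_{10+3b},a_{10+6b},\dots$ therefore cannot keep doubling for $Ct^3$ steps. We fix $j\ge10$ such that
\begin{equation}\label{pigeon}
a_{j+3b}\le2a_j+2,\qquad j+3b\le J .
\end{equation}
We also set $m=\lceil t\rceil+2$. Ports of generation $m$ within distance $J$ of $x$ have all their channels.

\subsection{The errors are small compared with the energy}

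\begin{lemma}\label{errors}
The expected rate of the drift $\mathcal D(\tilde F)$ at $x$ is at most $e^{-m}q_m\exp(-ct^{0.001})(a_j+1)$.
\end{lemma}

\begin{proof}
A port of generation $m'\le t$ is still open with probability at most $(1+2(t-m'))e^{-2(t-m')}$. Open cells of generation below $t/2$ thus have probability $\lesssim te^{-3t/2}$. Their drift is at most $t^C(a_j+1)$ on average, by Lemmas \ref{crude} and \ref{collar}.

Among the generations in $[t/2,t]$, open trap ports have probability $\lesssim e^{-m}$ and open weak ports have probability $\lesssim e^{-m}q_m$. Apply Propositions \ref{weak} and \ref{trap}(i), and then Lemma \ref{collar}. The mean drifts are at most $\exp(-ct^{0.02})(a_j+1)$ and $\exp(-ct^{0.001})(a_j+1)$ respectively.
\end{proof}

\begin{lemma}\label{observe}
As $t\to\infty$, uniformly in the other data,
\[
e^{-m}q_m\,a_j\le\exp(t^{o(1)})\Big(\sum_{|y-x|\le J}\E e_y(f)+1\Big).
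\]
\end{lemma}

\begin{proof}
Let $\chi$ equal $\chi_y=e^{-\dist(y,U_j)}$ on each cell $y$ of $U_{j+b}$, and $0$ elsewhere. Let $v$ be the coordinate of the potential along $\chi$. Let $\mathcal G_0$ be the following event. The set $U_{j+2b}\setminus U_j$ has no open cell. For $\xi-v\chi$, each cell of $U_{j+b}$ is $(\log t)^{0.9}$-tame, and the integrals over the discs it contains are at most $\frac12\log t$ in modulus.

The probability of $\mathcal G_0^c$ is smaller than any power of $1/t$. Apply Lemma \ref{collar} in $U_{j+3b}$ and use \eqref{pigeon}. We see that $\mathcal G_0^c$ contributes $o(1)(a_j+1)$ to $a_j$. Write $\E_0$ for the expectation when $U_{j+2b}$ carries a white noise and no open cell. By Lemma \ref{dom},
\[
a_j\le2\,\E_0\big[\|\Psi^j\|_{U_j}^2;\mathcal G_0\big]+1 .
\]

Let $\Psi^\chi$ be the wave with potential $\xi-v\chi$ and added absorption $\chi$. The resolvent identity and Lemma \ref{avg}(i) give
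\[
\E_v\|\Psi^j\|^2_{U_j}\le t^C\|\chi^{1/2}\Psi^\chi\|_2^2,\qquad\|\chi^{1/2}\Psi^\chi\|_2\le(2+|v|)\|\chi^{1/2}\Psi\|_2 .
\]
Let $\mathcal G$ be the part of $\mathcal G_0$ on which $|v|\le1$ and
\begin{equation}\label{gbound}
\|\one_yG\one_y\|\le t^{C_0}/\chi_y\quad\text{for all }y\in U_{j+b-1}.
\end{equation}
For $C_0$ large, Lemma \ref{avg}(iii) shows that $\mathcal G$ has probability at least $\frac12$ on $\mathcal G_0$, given everything but $v$. Hence
\begin{equation}\label{mass}
a_j\le t^C\,\E_0\Big[\sum_y\chi_y\|\Psi\|_{Q_y}^2;\mathcal G\Big]+1 .
\end{equation}
The outermost cells, where $\chi_y=e^{-b}$, contribute at most $t^Ce^{4t^3-b}\le1$, by \eqref{psi}.

Now fix $y\in U_{j+b-1}$ and work on $\mathcal G$. The noise in $Q_y$ is admissible for the generation $m$. Call a column $\psi$ of $\Psi$ \emph{visible at $y$} if $\|\psi\|^2_{Q_y}\ge10^{-5}\|\psi\|^2_{Q_y^+}$. The weights $\chi$ of neighbouring cells differ by a factor at most $e$. So the invisible columns, summed over $y$, carry at most half of the sum in \eqref{mass}. For a visible column, Lemma \ref{elliptic}(iii) with $N=1/r_m$ gives
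\[
\|\psi\|_{Q_y}\le\exp(t^{o(1)})\min\big(\|w^{1/2}\psi\|,\ \|\psi\|_{B_{1/4}}\big).
\]

We insert a port of generation $m$ at $y$. With $M$ as in Proposition \ref{trap}, there are two cases.

If $t^{C_0}/\chi_y>M$, we use a weak port of strength $\eta\in[\frac12,1]\,\chi_yt^{-C_0}$. Such a port occurs with probability at least $e^{-m}q_mt^{-C}$. By \eqref{gbound}, the new solution $\psi'$ satisfies $\|w^{1/2}\psi'\|\ge\frac12\|w^{1/2}\psi\|$. So it loses at least $\exp(-t^{o(1)})\chi_y\|\psi\|^2_{Q_y}$ to the port.

If $t^{C_0}/\chi_y\le M$, we use a trap port, which occurs with probability $e^{-m}$. Proposition \ref{trap}(ii) applies, and $M^{-C}\ge q_m$.

Sum over the visible columns and use the lower bound of Lemma \ref{dom} for the other cells. We obtain
\[
e^{-m}q_m\,a_j\le\exp(t^{o(1)})\Big(\sum_{|y-x|\le J}\E\Big[\sum_{y'}T_{yy'}F_{y'}^2;\ y\text{ is open}\Big]+1\Big).
\]
Finally $F_{y'}^2\le2|f_{y'}-f_y|^2+2J^4$, and the second term is handled by \eqref{ward} and \eqref{trace}.
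\end{proof}

Lemmas \ref{errors} and \ref{observe} give \eqref{rate}, and Proposition \ref{compare} is proved.

Let $\iota:\T_n\to\R^4$ be the standard flat embedding, scaled so that $|x-y|\le|\iota_x-\iota_y|\le C|x-y|$. Start from Lemma \ref{tail}(i) at a fixed large time $t_0$, and apply Proposition \ref{compare} at the levels $t_0,t_0^2,t_0^4,\dots$ Without mask, for all constant profiles $t$ and all $n$ large in terms of $t$, we get
\begin{equation}\label{bounded}
\E\QQ_t(\iota)\le Cn^2 .
\end{equation}

\section{Vanishing of the conductance}\label{sec:vanish}

Let $\Lambda(R)$ be the union of the cells $x$ with $|x|<R/2$.

\begin{proposition}\label{small}
For every $\delta>0$ there are arbitrarily large odd integers $L$, a torus, and a law for the state outside $\Lambda(9L)$, with the following property. Put an independent white noise in $\Lambda(9L)$. Take any mask $\zeta\le2/L$ on $\Lambda(9L)$ with $\zeta\ge1/L$ on $\Lambda(L)$ and on $\Lambda(9L)\setminus\Lambda(3L)$. Then
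\[
\E\big[L^{-1}\|\one_{\Lambda(L)}G\one_{\Lambda(9L)\setminus\Lambda(3L)}\|_2\big]\le\delta .
\]
\end{proposition}

\subsection{Choice of the scales}

We let the integer $t_0$ tend to infinity, and $o(1)$ refers to this limit. Let $L$ be an odd integer nearest to $e^{A_0t_0}$, and put $t_1=\lceil20\log L\rceil$ and $\ell=L^{1/10}$. Choose $k$ large in Lemma \ref{tail}, and then the constant $A_0$ large. This gives two bounds, valid for every mask. At the constant profile $t_0$,
\begin{equation}\label{short}
\E\sum_{|y-x|>\ell}T_{xy}|x-y|^2\le L^{-1}.
\end{equation}
Next, suppose that $|A|=O(L^2)$, that $\dist(A,B)\ge L$, and that a profile with values in $[t_0,t_1]$ equals $t_0$ outside $A\cup B$. Then
\begin{equation}\label{corridor}
\E\|S_{AB}\|_2^2=O(L^{-1}).
\end{equation}

For $i=1,2$, let $f^i(x)=\dist(x_i,n\Z)$ and $\sigma^i_n(t)=n^{-2}\E\QQ_t(f^i)$, without mask. Along a subsequence of the factorials, $\sigma^i_n(t)$ tends to a limit $\sigma^i(t)$ for each integer $t$. By Proposition \ref{compare} and \eqref{bounded}, $\sigma^i(t')\le\sigma^i(t)+C/t$ for $t'\ge t$. So $\sigma^i(t)$ converges as $t\to\infty$. We can therefore choose $n=n(t_0)$, divisible by $(L^2)!$, such that
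\begin{equation}\label{nogain}
\sigma^i_n(t_0)-\sigma_n^i(t_1)=o(1),\qquad i=1,2 .
\end{equation}

Small masks are harmless at time $t_0$. Consider the masks $s\zeta$, $0\le s\le1$. On the other channels, the derivative of $S$ in $s$ has trace norm at most $2\tr(\zeta\im G)$. The rows of $S-1$ that belong to the mask have squared Hilbert--Schmidt norm at most $4\tr(\zeta\im G)$. Since $\|\cdot\|_2^2\le\|\cdot\|\,\|\cdot\|_1$, \eqref{trace} gives
\begin{equation}\label{mask}
\E\|S^\zeta-S^0\oplus1\|_2^2\lesssim\sum_x\zeta_x .
\end{equation}

All masks below satisfy $\zeta=O(1/L)$ and $\sum_x\zeta_x=O(L)$. Let $\varphi=\varphi_0(\cdot/L)$, where $\varphi_0$ is fixed, Lipschitz, piecewise smooth and compactly supported. For every slow profile,
\begin{equation}\label{capacity}
\E\QQ(\varphi)\le C\int|\nabla\varphi_0|^2+o(1).
\end{equation}
Indeed, at time $t_0$ and without mask, this follows from translation invariance and \eqref{bounded}. By \eqref{mask}, adding the mask changes the square root of the energy of the pairs $|x-y|\le\ell$ by $O(\ell L^{-1/2})$ in $L^2(\PP)$. The other pairs are negligible by \eqref{short}. Proposition \ref{compare} then gives the general case.

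\subsection{The first variation is small}

Fix a large integer $K$. Let $\mathcal R$ be the periodic set, of period $20K^2L$, whose complement in the central period square is $\Lambda(4K^2L)\setminus\Lambda(20L)$. Consider the slow profile
\[
\mathbf t(x)=\min\big(t_1,\ t_0+t_0^{-20}\dist(x,\mathcal R)\big).
\]
In each period square, it leaves an island of open cells surrounded by a wide closed region.

Fix $i\in\{1,2\}$. Let $g$ and $F$ be Lipschitz truncations of the coordinate $x_i$, both of the form $L\varphi_0(\cdot/L)$. The function $g$ equals $x_i$ on $\Lambda(21L)$ and vanishes outside $\Lambda(30L)$. The function $F$ equals $x_i$ on $\Lambda(6K^2L)$ and vanishes outside $\Lambda(7K^2L)$.

\begin{lemma}\label{variation}
At the profile $\mathbf t$ and without mask, $\E|\QQ(F,g)|=o(L^2)$.
\end{lemma}

\begin{proof}
Let $f=f^i$, and let $g_p$ be the translates of $g$ by the periods. For $0<a<1$, set
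\[
\tilde f=f-a\sum_p\operatorname{sgn}\big(\QQ_{\mathbf t}(f,g_p)\big)g_p .
\]
Proposition \ref{compare} from $t_0$ to $\mathbf t$, together with \eqref{bounded}, gives
\[
\E\QQ_{\mathbf t}(\tilde f)\le\big(\sigma_n^i(t_0)+o(1)+Ca^2\big)n^2-2a\sum_p\E|\QQ_{\mathbf t}(f,g_p)| .
\]
The increments of $\tilde f$ are dominated by those of $C\iota$. The same proposition from $\mathbf t$ to $t_1$ thus gives $\E\QQ_{\mathbf t}(\tilde f)\ge\E\QQ_{t_1}(\tilde f)-o(n^2)$. By \eqref{trace}, $\E\QQ_{t_1}(\tilde f-f)\lesssim L^2e^{-t_1/2}n^2=o(n^2)$. So $\E\QQ_{t_1}(\tilde f)=(\sigma^i_n(t_1)+o(1))n^2$. Using \eqref{nogain} and then letting $a\to0$, we get
\[
\sum_p\E|\QQ_{\mathbf t}(f,g_p)|=o(n^2).
\]

Hence there is a period square, on which $f$ has slope $1$, such that $\E|\QQ(f,g_p)|=o(L^2)$. Translate it to the origin and subtract $f(0)$. Then
\[
|\QQ(f-F,g)|\lesssim L\sum_{x\in\Lambda(30L)}\ \sum_{y\notin\Lambda(6K^2L)}T_{xy}|x-y| .
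\]
The sum of the $T_{xy}$ over these pairs has expectation $O(L^{-1})$, by \eqref{corridor} with $A=\Lambda(5K^2L)$. The sum of the $T_{xy}|x-y|^2$ has expectation $O(L^2)$, by periodicity and $\E\QQ_{\mathbf t}(\iota)\lesssim n^2$. Cauchy--Schwarz concludes.
\end{proof}

\subsection{The island carries little energy}

Let $\mathcal N$ be the event that, at the profile $\mathbf t$, no cell of $\Lambda(3K^2L)\setminus\Lambda(21L)$ is open. It has probability $1-o(1)$. On $\mathcal N$, the open cells split into an inner group $I$ and an outer group $O$.

Let $R=\Lambda(2KL)\setminus\Lambda(KL)$. We add the mask $\tau\one_R$, where $\tau=A_1/L$ and $A_1$ is a large constant.

\begin{lemma}\label{island}
Given $\delta>0$, one can choose $K$ and then $A_1$ so that the following holds for all large $t_0$. With probability at least $1-\delta$, the event $\mathcal N$ holds and $\|[S_{II},x_i]\|_2^2\le\delta L^2$.
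\end{lemma}

\begin{proof}
Treat the whole mask as one channel $(\one_R,\tau)$ and use the notation of \eqref{close}, with $S_0=S(i\tau)$ acting on $I\oplus O$. We first collect four properties. Each holds on $\mathcal N$ outside an event of probability $\delta/5$.

(a) Given $\kappa>0$, we have $\|U\|_2^2+\|S_{OI}\|_2^2\le\kappa$ if $K$ is large. This follows from \eqref{capacity}, applied to logarithmic cut-offs between $I$ and $R$, and between $R$ and $O$. Their Dirichlet integrals are $O(1/\log K)$. We take $\kappa$ small, so that $\|S_0^{-1}\|\le2$.

(b) By \eqref{capacity} again, $\|[S_0,F]\|_2+\|[S_0,g]\|_2\le K_1L$. Here and below, $K_1$ denotes constants which depend on $K$ and $\delta$, but not on $A_1$.

(c) By \eqref{peierls} and Lemma \ref{screen} in $R$, together with (a), $\|S_{OI}\|_2\le Ce^{-cA_1}$.

(d) Let $\mathrm P$ be the Cauchy law of scale $\tau$, and fix an integer $k$. For large $t_0$,
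\[
\mathrm P\{z\in\R:\ |\QQ_{S(z)}(F,g)|>100^{-k}L^2\}\le1/8 .
\]
Indeed, $S(z)$ is the scattering matrix without mask, for the potential shifted by $-z\one_R$. If $|z|=O(\tau)$, this shift is bounded in $L^2$, uniformly in $L$. On $\mathcal N$, the law of the potential in $R$ has density $1+o(1)$ with respect to white noise. So (d) follows from Lemma \ref{variation}, the Cameron--Martin formula and Fubini's theorem.

Fix a state with these four properties. For an invertible operator $A$ on $I\oplus O$, put
\[
H(A)=\tfrac12\tr\big(A^{-1}[A,g]\,A^{-1}[A,F]\big).
\]
If $A$ is unitary, then $A^{-1}[A,g]=[A,g]^*A$. Hence $H(S(z))=\QQ_{S(z)}(F,g)$ for real $z$. We now carry the smallness of this quantity from the real line to the point $i\tau$.

The bounded analytic function $S(z)$ is the Poisson integral of its unitary boundary values. Therefore $\int\Delta\Delta^*\,d\mathrm P=1-S_0S_0^*=UU^*$. So $\Delta$ belongs to the Hilbert--Schmidt valued Hardy space $H^2$, and $\int\|\Delta\|_2^2\,d\mathrm P\le\kappa$. Define $H_k(z)$ like $H(S(z))$, with $S(z)^{-1}$ replaced by
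\[
\sum_{l=0}^k\big(-S_0^{-1}\Delta(z)\big)^lS_0^{-1}.
\]
This function is analytic, and $H_k(i\tau)=H(S_0)$. Since $\|\Delta\|\le2$, property (b) gives
\[
|H_k|\le K_116^kL^2(1+\|\Delta\|_2)^2 .
\]
In particular, $H_k$ is in the Hardy space $H^1$.

Where $z$ is real and $\|\Delta\|_2\le1/200$, we have $|H_k-H(S(z))|\le K_1100^{-k}L^2$. By (d) and Markov's inequality, $|H_k|\le K_1100^{-k}L^2$ on a set of $\mathrm P$-measure at least $3/4$. The submean inequality for $\log|H_k|$ yields
\[
|H(S_0)|\le K_1100^{-3k/4}16^{k/4}L^2 .
\]
We choose $k$ so that this is at most $\kappa^2L^2$.

By (b) and (c), for $A_1$ large, replacing $S_0$ by $S_{II}\oplus S_{OO}$ changes $H$ by at most $\kappa^2L^2$. Since $g=0$ on $O$ and $g=F=x_i$ on $I$, we obtain
\[
|\tr M^2|\le4\kappa^2L^2,\qquad M=x_i-S_{II}^{-1}x_iS_{II}.
\]
By (a), $\|S_{II}^{-1}-S_{II}^*\|_2\lesssim\kappa$. As $|x_i|\le21L$ on $I$, this gives $\|M-M^*\|_2\lesssim\kappa L$. Finally $\|M\|_2^2\le|\tr M^2|+\|M\|_2\|M-M^*\|_2$, so that
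\[
\|[S_{II},x_i]\|_2\le\|M\|_2\le C\kappa L .
\]
The last constant is universal, and it suffices to take $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $A=\Lambda(10L)$ and
\[
\mathcal I=\sum_{x,y\in A,\ |x-y|\le\ell}T_{xy}|x-y|^2 .
\]
By Lemma \ref{island} for $i=1,2$, we have $\mathcal I\le2\delta L^2$ with probability at least $1-2\delta$, at the profile $\mathbf t$ and with the mask $\tau\one_R$.

We bring this back to time $t_0$. Between $t_0$ and $\mathbf t$, only channels in $B=\Lambda(20L)^c$ are closed. By Lemma \ref{crude}, the increment of $S_{AA}$ at such a closing has conditional mean and variance $\lesssim\|\one_AU\|_2^2$. By \eqref{corridor}, the sum of these quantities has expectation $O(t_1/L)$. So $S_{AA}$ changes by $o(1)$ in Hilbert--Schmidt norm, in probability.

The function $\sqrt{\mathcal I}$ is $\ell$-Lipschitz for that norm. By \eqref{mask}, we may therefore also replace $\tau\one_R$ by the mask $\zeta$ of the proposition. Let $\varphi=\varphi_0(\cdot/L)$ equal $1$ on $\Lambda(L)$ and $0$ outside $\Lambda(3L)$. With \eqref{short}, we find that the event $\mathcal E=\{\QQ_{t_0}(\varphi)\le C\delta\}$ has probability at least $1-3\delta$, uniformly in $\zeta$.

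Apply Proposition \ref{compare} to $\tilde f=\one_{\mathcal E}\varphi$. It gives $\E[\QQ_{t_1}(\varphi);\mathcal E]\le C\delta+o(1)$. Since $\E\QQ_{t_1}(\varphi)\le C$ by \eqref{capacity}, we get $\E\sqrt{\QQ_{t_1}(\varphi)}\lesssim\sqrt\delta$. The quantity in the proposition is at most $\sqrt{\QQ_{t_1}(\varphi)}$. By Lemma \ref{dom}, the law of the state in $\Lambda(9L)$ at time $t_1$ dominates half the law of a white noise with no open cell. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Anderson localization}\label{sec:loc}

We now work with the white noise on $\R^2$ or on a torus.

\subsection{Decay of the fractional moments}

The next argument is a version of the fractional moment method of \cite{AENSS}. The absorption and the averaging variables have size $1/L$, which is the size of the gradient of a cut-off. For this reason no power of $L$ is lost.

Take $L$ from Proposition \ref{small}, with $\delta$ to be chosen, and fix $z$ with $\im z>0$ and $|z-E|\le1/L$. For a union of cells $Z$, let $G^Z=(\HH-z-iL^{-1}\one_Z)^{-1}$. Define
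\[
\phi(D)=\sup\E\|\one_BG^Z\one_y\|_2^{1/4},
\]
where the supremum is over $Z$, over the translates $B\subset Z$ of $\Lambda(L)$, and over $y$ with $\dist(B,y)\ge D$. Lemma \ref{avg}(iii) gives
\begin{equation}\label{apriori}
\E\|\one_BG^Z\one_y\|_2^2\le L\,\E\tr(\one_y\im G^Z)\lesssim L .
\end{equation}

\begin{proposition}\label{fm}
If $\delta$ is small and $L$ is large, then $\phi(D)\le C_Le^{-D/L}$, uniformly in $z$ and in the size of the torus.
\end{proposition}

\begin{proof}
Let $B=\Lambda(L)$ and $D\ge27L$. Consider the rings $R_k=\Lambda(3^{k+1}L)\setminus\Lambda(3^kL)$, for $k\ge1$ and $3^{k+1}L\le D$. Let $v_k$ be the coordinate of $\xi$ along $\one_{R_k}$.

For the noise $\xi-v_k$ on $R_k$, choose a cut-off $\theta_k$ which passes from $1$ to $0$ well inside $R_k$. Let $N_k/L$ be its constant $N\|\nabla\theta_k\|_\infty$ in Lemma \ref{elliptic}(ii). By \eqref{peierls} and Lemma \ref{tame}, we can arrange that
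\[
\PP(N_k>C_0)\le Ce^{-c3^kL},
\]
and that all moments of $N_1$ are bounded uniformly in $L$. On the exceptional event we simply take a linear cut-off.

Fix $k\ge2$, and introduce two auxiliary resolvents.
\begin{itemize}
\item The resolvent $\hat G$ has the exterior given by Proposition \ref{small}, sampled independently. In $\Lambda(9L)$ its operator is that of $G^Z$, except that $v_1$ is removed and $R_1$ is added to $Z$.
\item The resolvent $G'$ is defined like $G^Z$, except that the noise in $\Lambda(3^kL)$ is resampled, $v_k$ is removed, and $R_k$ is added to $Z$.
\end{itemize}
Put $W=L^{-1}\|\one_B\hat G\one_{R_1}\|_2$ and $W'=\|\one_{R_k}G'\one_y\|_2$. Lemma \ref{elliptic}(ii), used with $\theta_1$ and with $1-\theta_k$, gives
\[
\one_BG^Z\one_y=(M_0+Lv_1M_1)\,\one_{R_1}G^Z\one_{R_k}\,(M'_0+Lv_kM'_1).
\]
Here $\|M_l\|_2\lesssim(1+N_1)W$ and $\|M_l'\|_2\lesssim(1+N_k)W'/L$, and these operators do not depend on $(v_1,v_k)$.

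The coordinate of $\xi$ along $\one_{R_1\cup R_k}$ has density $\lesssim3^kL$. By Lemma \ref{avg}(ii) and Cauchy--Schwarz,
\[
\E_{v_1,v_k}\|\one_BG^Z\one_y\|_2^{1/4}\le C^k\big((1+N_1)(1+N_k)WW'\big)^{1/4}.
\]

Because of the absorption on $R_k$, restoring $v_k$ changes $W'$ by a factor at most $1+L|v_k|$. Covering $R_k$ by translates of $B$, we get
\[
\E[(W')^{1/4}]\le C^k\phi(D-3^{k+1}L).
\]
We restore $v_1$ in $W$ in the same way. We remove the shift $\re z-E$ on $\Lambda(9L)$ by the Cameron--Martin formula, its $L^2$ norm being bounded. H\"older's inequality and Proposition \ref{small} then give $\E[((1+N_1)W)^{1/4}]\lesssim\delta^{1/4}$.

We use these bounds with the first $k\ge2$ such that $N_k\le C_0$. The variables $(N_1,W)$, $(N_2,\dots,N_{k-1})$ and $W'$ are independent. If there is no such $k$, we use \eqref{apriori} and Cauchy--Schwarz. Thus
\[
\phi(D)\le C\delta^{1/4}\Big(\phi(D-27L)+\sum_{k\ge3}C^ke^{-c3^kL}\phi(D-3^{k+1}L)\Big)+C_Le^{-cD},
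\]
where $C$ and $c$ do not depend on $L$. For $\delta$ small and $L$ large, the finite number $\phi_s=\sup_D\min(e^{D/L},s)\phi(D)$ therefore satisfies $\phi_s\le\frac12\phi_s+C_L$. Let $s\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

We pass to second moments, as Graf \cite{Gr} did on the lattice. Let $G=(\HH-z)^{-1}$ and $\eps=\im z$. Let $B$ be the translate of $\Lambda(L)$ centred at $x$, and let $v$ be the coordinate of $\xi$ along $\one_B$. Define $W=\|\one_BG^B\one_y\|_2$, with $v$ removed. As above, $\E W^{1/4}\le C_Le^{-|x-y|/L}$.

The resolvent identity and Lemma \ref{avg}(i) give $\E_v[\eps\|\one_xG\one_y\|_2^2]\le C_LW^2$. By Lemma \ref{avg}(iii), the same quantity is at most $C_LN^2$ if $Q_x$ is $N$-tame for $\xi-v$. Since $\min(N^2,W^2)\le N^2W^{1/8}$, Cauchy--Schwarz yields
\begin{equation}\label{second}
\eps\,\E\|\one_x(\HH-E'-i\eps)^{-1}\one_y\|_2^2\le Ce^{-c|x-y|}
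\end{equation}
for $E'$ near $E$ and all small $\eps$. On tori of side $O(L)$, this follows directly from Lemma \ref{avg}(iii). The energy $E$ was arbitrary. By compactness, \eqref{second} holds uniformly for $E'$ in any compact interval $I$.

By Lemma \ref{avg}(iii), the endpoints of $I$ are almost surely not eigenvalues. By Lemma \ref{elliptic}(i), $\one_x(\HH-i)^{-1}$ is compact. For $u\in L^2(Q_y)$, Wiener's theorem therefore gives
\[
\frac\eps\pi\int_I\|\one_x(\HH-E'-i\eps)^{-1}u\|^2\,dE'\ \underset{\eps\to0}{\longrightarrow}\ \sum_{\lambda\in I}\|\one_xP_\lambda u\|^2 .
\]
The sum over $x$ of the left side is at most $\|u\|^2$, and tends to $\|\one_I(\HH)u\|^2$. After taking expectations, \eqref{second} allows us to exchange this sum with the limit. So $\|\one_I(\HH)u\|^2=\sum_{\lambda\in I}\|P_\lambda u\|^2$ almost surely. Taking countably many $u$ and $I$ shows that the spectrum is pure point.

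Fatou's lemma also gives $\E\sum_{\lambda\in I}\|\one_xP_\lambda\one_y\|_2^2\le Ce^{-c|x-y|}$. Since $P_\lambda^2=P_\lambda$,
\[
\|\one_xP_\lambda\one_y\|_1\le\sum_{x'}\|\one_xP_\lambda\one_{x'}\|_2\,\|\one_{x'}P_\lambda\one_y\|_2 ,
\]
and \eqref{corr} follows by Cauchy--Schwarz. This proves Theorem \ref{main}, and the dynamical bound of Corollary \ref{cor} is immediate.

Finally, \eqref{corr} implies that almost surely $P_\lambda u$ decays exponentially, for every $\lambda$ and every compactly supported $u$. These vectors are dense in each eigenspace. The Gram--Schmidt procedure gives the required basis. \qed

\appendix

\section{Proofs of the two local estimates}

\subsection{Level repulsion: proof of Proposition \ref{weak}}

At the cost of a factor $2$, we drop the conditioning on admissibility. The trap potential, if there is one, is supported in $B_{1/4}$ and depends only on the noise there. We set it to zero where it is not defined. Let $A$ be the annulus $\{w>0\}$.

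Cover $A$ by a grid of $p$ equal squares with indicators $\one_j$, where $p$ is a large fixed power of $t$. Let $\Pi$ be the projection on the functions which are constant on each square. Write
\[
\xi=\xi'-w(v+\theta),\qquad\theta=\sum_j\theta_j\one_j ,
\]
where $\xi'$, $v$ and the $\theta_j$ are independent, and $v,\theta_j$ are centred Gaussians of standard deviation $p^{-2}$. The law of $\xi'$ is at most $2\mu$.

Let $G^\flat$ and $\Psi^\flat$ correspond to the potential $\xi'$ and the channel $(w,1)$. Put $\mathbf e=\|w^{1/2}\Psi^\flat\|_2^2$ and $\mathbf s=\tr(w\im G^\flat)$, so that $\mathbf e\le e^{4t^3}\mathbf s$.

Let $\Gamma'$ be the absorption of all the other channels. For $\im s\ge0$, let $K_{s,\theta}(z)$ be the operator $K(z)$ for the weight $w$ and the potential $\xi'-w\theta$, with $-i\Gamma'$ replaced by $-s\Gamma'$. The actual state has $s=i$ and $z=v+i\eta$. For real $s$, we have $K_{s,\theta}(z)=(\mathcal A_s-\theta-z)^{-1}$, where $\mathcal A_s$ is real and self-adjoint, with compact resolvent.

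\subsubsection*{Regularity}
Let $A'$ be the part of $A$ at rescaled distance at least $t^{-7}$ from $\partial A$. On discs of radius $t^{-20}$ centred in $A'$, the weight $w$ is constant up to a factor $1+o(1)$. On $A\setminus A'$ we have $w\le e^{-t^7}$. If $A$ is $N$-tame with $N\ge t^{20}$, then \eqref{HS} on these discs gives
\[
\mathbf s\le t^CN^2+e^{-t^7}\tr(\one_A\im G^\flat).
\]
The last trace has expectation at most $t^C$, by Lemma \ref{avg}(iii) on a slightly larger annulus. Hence $\mathbf s\le t^C$ outside an event of probability $e^{-ct^6}$.

In all cases, $\Err\lesssim(1+|v|+\|\theta\|_\infty)^2\mathbf e/\eta$ and $1/\eta\le e^{2t^5}$. By the bound on $\mathbf s$ and Cauchy--Schwarz, any event of probability $e^{-ct^6}$ contributes less than $e^{-2t}$ to $\E[\Err]$. We call such events \emph{negligible}. In particular, we may assume that $\mathbf s\le t^C$ and $|v|+\|\theta\|_\infty\le1/(10p)$.

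Call a real $s$ \emph{regular} if
\[
\|(1-\Pi)K_{s,0}(i)\|\le10^{-3}.
\]
For each $|s|\le e^{\sqrt t}$, the event that $s$ is not regular is negligible. Indeed $|s\Gamma'|\le1$ on $Q$. By Lemmas \ref{tame} and \ref{avg}(iii), outside a negligible event, $A$ is $t^{20}$-tame and the corresponding resolvent has norm at most $e^{t^6}$ on $L^2(A)$. For $\|f\|=1$, the function $K_{s,0}(i)f$ is then $o(1)$ in $L^2(A\setminus A')$. Near $A'$ its $\mathscr C^\alpha$ norm is at most $t^C$, by De Giorgi's estimate on the above discs. It suffices to take $p$ large.

\subsubsection*{Repulsion for a self-adjoint exterior}
Fix a regular $s$. We claim that, for $\beta>0$,
\begin{equation}\label{repulsion}
\PP_\theta\big(\|\theta\|_\infty\le\tfrac1{10p},\ \mathcal A_s-\theta\text{ has two eigenvalues in }[-2,2]\text{ at distance}\le\beta\big)\le p^C\beta .
\end{equation}
Eigenvalues are counted with multiplicity, and we may assume $\beta\le p^{-10}$.

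For $\|\theta\|_\infty\le1$, each vector $\phi$ in the spectral subspace of $\mathcal A_s-\theta$ for $[-5,5]$ satisfies $\|(1-\Pi)\phi\|\le10^{-2}\|\phi\|$. This subspace thus has dimension at most $p$. Choose $E_0\in[-4,-3]$ at distance at least $1/(2p+2)$ from the spectrum of $\mathcal A_s$. For $\|\theta\|_\infty\le1/(5p)$, put $R(\theta)=(\mathcal A_s-\theta-E_0)^{-1}$. Let $\Sigma_k(\theta)$ be the sum of its $k$ largest eigenvalues, for $k\le p$. With $e_j$ the $j$-th coordinate vector, set
\[
D_{jk}(\theta)=\Sigma_k(\theta+ae_j)+\Sigma_k(\theta-ae_j)-2\Sigma_k(\theta),\qquad a=C_1p\beta .
\]
By Ky Fan's maximum principle, $D_{jk}\ge-Cp^4a^2$. Multiply the Gaussian density by a smooth cut-off and move the second difference onto the product. This shows that the average of $D_{jk}$ is at most $p^Ca^2$. Therefore $D_{jk}\ge ca/p$ has probability at most $p^Ca$ in the region of \eqref{repulsion}.

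Suppose now that the event in \eqref{repulsion} holds. Let $\phi_1,\phi_2$ be real orthonormal eigenfunctions for two consecutive close eigenvalues, of ranks $k$ and $k+1$ for $R(\theta)$. We have $|x^2-y^2|+2|xy|\ge x^2+y^2$, and $\phi_1,\phi_2$ are close to their images under $\Pi$. Hence
\[
\sum_j\Big(\Big|\int\one_j(\phi_1^2-\phi_2^2)\Big|+2\Big|\int\one_j\phi_1\phi_2\Big|\Big)\ge1 .
\]
So for some $j$ there are unit vectors $\phi_\pm$ in their span with $\int\one_j(\phi_+^2-\phi_-^2)\ge c/p$. Test $\Sigma_k(\theta\pm ae_j)$ on $\phi_\pm$ and the first $k-1$ eigenvectors of $R(\theta)$. Since $\partial_jR=R\one_jR$, we get
\[
D_{jk}\ge ca/p-C\beta-Cp^4a^2\ge ca/(2p)
\]
for $C_1$ large. A union bound over $j$ and $k$ proves \eqref{repulsion}.

\subsubsection*{Return to the dissipative exterior}
Let $\mathcal B$ be the set of $\theta$, with $\|\theta\|_\infty\le1/(10p)$, such that $s_2(\rho K_{i,\theta}(v+i\rho))>s_*$ for some $|v|\le1$. Let
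\[
\Phi(s,\theta)=\sup_{|v|\le1}\big\|\wedge^2\big(\rho K_{s,\theta}(v+i\rho)\big)\big\|\le1 .
\]
Then $\Phi(i,\theta)\ge s_*^2$ on $\mathcal B$. The operator inside the norm is bounded and analytic in $s$. So $\Phi(i,\theta)$ is at most the standard Cauchy average of $\Phi(s,\theta)$.

For regular $s$, we have $\Phi(s,\theta)\le2\sqrt\rho$ outside the event \eqref{repulsion} with $\beta=\sqrt\rho$. Consequently
\[
\PP_\theta(\mathcal B)\le t^C\big(\sqrt\rho+e^{-\sqrt t}+\omega\big).
\]
Here $\omega$ is the Cauchy measure of the irregular $s$ with $|s|\le e^{\sqrt t}$. Since $\E\omega\le e^{-ct^6}$, its contribution is negligible.

\subsubsection*{Conclusion}
Write $K=K_{i,\theta}$. The resolvent identity gives
\[
w^{1/2}\Psi_z=\big(1+K(z)(z-i+\theta)\big)w^{1/2}\Psi^\flat,\qquad K(z)=\big(1+K(z)(z-i+\theta)\big)K_{i,0}(i).
\]
Moreover $\|K_{i,0}(i)\|_2^2\le\mathbf s$. With Lemma \ref{avg}(i), we deduce
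\[
e(v+i\rho)\lesssim\mathbf e/\rho,\qquad\E_v\,e(v+i\eta)\le t^C\mathbf e,\qquad\E_v\big(\eta\|K(v+i\eta)\|\big)^2\le t^C\eta .
\]
By the definition of $\Err$, it follows that $\E_v[\Err]\le t^C\mathbf e\,(\eta^{1/4}/\rho+\one_{\mathcal B})$. We average over $\theta$ and $\xi'$, and recall that $\rho=\eta^{1/8}$. \qed

\subsection{The trap: proof of Proposition \ref{trap}}

We work in the rescaled disc $B_1$, and use \eqref{doob} to put $\LL$ in divergence form. When the added potential has nonnegative real part, the modulus of a solution is a subsolution, by Kato's inequality. In $B_{1/4}$ we divide once more by a positive solution for the potential $u\one_{B_{1/4}}$. Constants are then solutions there before the barrier is added. Integrals are taken with the resulting weight, which is comparable to one. Write $B=B(y,r)$ and $2B=B(y,2r)$.

Let $P$ solve the equation with the barrier $h\one_B$ in $2B$, with boundary value $1$. Put $\kappa=\sup_DP$. Inside the barrier, the supremum of $P$ drops by a fixed factor across each layer of width $h^{-1/2}$. A Harnack chain gives a matching lower bound. Since $r\sqrt h=m^{0.06}$,
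\[
\exp(-Cm^{0.06})\le\kappa\le\exp(-cm^{0.06}),\qquad\inf_DP\ge c\kappa .
\]
Every solution $\phi$ of the barrier equation in $2B$, with or without the mask, satisfies
\begin{equation}\label{kappa}
\sup_D|\phi|\le\kappa\sup_{2B}|\phi| .
\end{equation}

Let $G^0$ and $G^h$ be the Dirichlet Green operators of $B_{1/5}$, without and with the barrier, and without mask. The operator $K^h=\one_DG^h\one_D$ has top eigenvalue $1/\lambda$. Its normalized eigenfunction $\phi_0>0$ is comparable to a constant on $D$, by Harnack's inequality. The ground state representation and Poincar\'e's inequality on $D$ show that the next eigenvalue is at most $1/(\lambda+ch)$.

Let $G^b$ be the full resolvent with the potential $V$ and the companion, and let $K^b=\one_DG^b\one_D$. Adding $-z\one_D$ transforms a solution $\psi^b$ into $\psi^z$, where
\begin{equation}\label{BS}
(1-zK^b)\one_D\psi^z=\one_D\psi^b,\qquad\one_DG_z\one_D=K^b(1-zK^b)^{-1}.
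\end{equation}

\subsubsection*{Upper bound}
Thanks to the companion, $\|w^{1/2}G^bw^{1/2}\|\le t^C/\delta$. Subtract from $G^b$ the Dirichlet resolvent of $B_1$. The difference has a kernel which is a solution in each variable. This kernel is thus bounded by $t^C/\delta$ on the middle circle of the annulus, and inside by the maximum principle. The Dirichlet kernels of $B_1$ and $B_{1/5}$ differ by $O(1)$ on $B_{1/6}\times B_{1/6}$. We apply \eqref{kappa} in each variable, and then remove the mask from the Dirichlet problem. We also apply \eqref{kappa} to the columns of $\Psi^b$. This gives
\[
\|K^b-K^h\|\le t^C\big(\kappa^2/\delta+e^{-\sqrt t}\big),\qquad\|\Psi^b\|_D\le t^C\kappa\|w^{1/2}\Psi^b\|_2 .
\]

Both $\kappa$ and $e^{-\sqrt t}$ are smaller than any power of $\delta$. When the trap channel is given the strength $\delta$, we have $\|(1-zK^h)^{-1}\|\le t^C/\delta$. So we may replace $K^b$ by $K^h$ in the second formula of \eqref{BS}, with an error $o(1)$. By the spectral gap of $K^h$, the hypothesis of Lemma \ref{onepole} holds with $\rho=\delta$. Hence
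\[
\Err\lesssim e(i\delta)\le t^C\kappa^2\delta^{-1}\|w^{1/2}\Psi^b\|_2^2 ,
\]
which proves (i).

\subsubsection*{Lower bound}
Normalize $\|\psi\|_Q=1$. First add the companion and remove the mask in $B_1$. Since $M^C\delta\to0$, a Neumann series shows that the hypotheses persist, with $M^2$ in place of $M$.

Next add $u\one_{B_{1/4}}$, and call the results $G^1$ and $\psi^1$. Apply Lemma \ref{avg} in the rescaled coordinates. With probability at least $\frac12$ in $u$,
\[
\|\one_{B_{1/5}}G^1\one_{B_{1/5}}\|\le C,\qquad\|\one_{B_1}G^1\one_{B_1}\|\le M^C .
\]
For the second bound, expand $G^1$ twice around $G$ and use $\|\one_{B_{1/4}}G\one_{B_1}\|_2\le M^C$. The resolvent identity then gives $\|\psi^1\|_{B_1}\le M^C$ and $\|\psi^1\|_{B_{1/4}}\ge M^{-C}$. By the three spheres inequality in $B_{1/2}$, there is a point of $B_{1/10}$ where $|\psi^1|\ge M^{-C}$.

From this point, move by at most $t^{-0.01}$ to a point where $|\psi^1|$ is twice as large, as long as this is possible. This stops after $O(\log M)$ steps, at some $y_0\in B_{1/9}$. With probability at least $cr^2$, we have $|y-y_0|\le r$. De Giorgi's estimate then gives
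\begin{equation}\label{flat}
\psi^1=a\,(1+O(t^{-c}))\quad\text{on }2B,\qquad a=\psi^1(y_0),\quad|a|\ge M^{-C}.
\end{equation}

Now add the barrier. The kernel of $G^{\rm reg}=G^1-G^0$ is bounded in $\mathscr C^\alpha(B_{1/6}\times B_{1/6})$. Put $\sigma=h\one_B\psi^b$ and $\beta=\psi^1-G^{\rm reg}\sigma$. Then $\psi^b=\beta-G^0\sigma$, which means
\[
\psi^b=\beta-G^h(h\one_B\beta).
\]
Let $P_1=1-G^h(h\one_B)$, which takes values in $[0,1]$. The capacity of $B$ in $B_{1/5}$ is of order $1/\log t$. Comparison with the equilibrium potential, and Harnack's inequality, give
\[
\int_BhP_1\lesssim1/\log t,\qquad P_1\ge c/\log t\quad\text{on }\partial(2B).
\]

Let $\bar\beta=\sup_{2B}|\beta|$. We have $|\psi^b|\le2\bar\beta P$ on $2B$, and $\int_BhP\lesssim1$ by Caccioppoli's inequality. So $\int|\sigma|\lesssim\bar\beta$. By symmetry of $G^h$, we also have $|\int\sigma|=|\int_Bh\beta P_1|\lesssim\bar\beta/\log t$. Therefore, on $2B$, the function $G^{\rm reg}\sigma$ is $O(\bar\beta/\log t)$ and has oscillation $O(r^\alpha\bar\beta)$. By \eqref{flat}, $\beta=a'(1+O(t^{-c}))$ on $2B$, with $a'=a(1+o(1))$. Hence $\psi^b=a'(P_1+O(t^{-c}))$ there. The maximum principle gives $\re(\psi^b/a')\ge cP/\log t$ in $2B$, and thus
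\begin{equation}\label{coupling}
\Big|\int_D\phi_0\psi^b\Big|\ge M^{-C}\kappa .
\end{equation}

Apply the same argument to $(G^b-G^h)f$, for $f$ supported in $2B$. The function $\psi^1$ is then replaced by $G^{\rm reg}(f-h\one_BG^hf)$, which is $O(\int|f|)$. We find that the kernel of $G^b-G^h$ is bounded on $2B\times2B$. By \eqref{kappa} in each variable,
\begin{equation}\label{detune}
\|K^b-K^h\|\lesssim\kappa^2 .
\end{equation}
The resolvent identity also gives $\|\one_{B_1}G^b\one_{B_1}\|\le M^C$. Restoring the mask therefore changes $K^b$ and $\psi^b$ by at most $M^Ce^{-\sqrt t}$, which preserves \eqref{coupling} and \eqref{detune}.

Finally, with probability at least $1/t$, the strength $\eta$ lies in $[\kappa^2,2\kappa^2]$. The port then corresponds to $z=\lambda+O(\kappa^2)$. By \eqref{detune}, $\|(1-zK^b)\phi_0\|\le t^C\kappa^2$. Pairing \eqref{BS} with $\phi_0$ and using \eqref{coupling}, we get $\|\psi'\|_D\ge M^{-C}/\kappa$. So $\eta\|\psi'\|_D^2\ge M^{-C}$ with probability at least $t^{-C}$, which proves (ii). \qed

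\end{document}
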